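\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bs}{\backslash}
\newcommand{\fr}{\mathfrak}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral decomposition]{On the spectral decomposition for arbitrary linear algebraic groups}
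\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The space $L^2(G(F)\bs G(\A))$ was decomposed by Selberg and Langlands for reductive $G$, and by Moore for unipotent $G$.

We decompose it for every linear algebraic group over a number field. The summands are indexed by the rational coadjoint orbits of unipotent type. Each is spanned by wave packets of Eisenstein series that come from a double cover of a reductive group. We determine when two summands can share a constituent. For connected solvable groups the multiplicities are the orders of explicit subgroups of Tate--Shafarevich groups.

The reduction to the reductive case also holds for all lattices, arithmetic or not, in real algebraic groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Eisenstein series owe their place in harmonic analysis to the problem of decomposing $L^2(\Gamma\bs G)$ for a lattice $\Gamma$ in a Lie group $G$. For reductive groups, Selberg and Langlands expressed this space in terms of the discrete spectra of Levi subgroups \cite{La,MW}. Bernstein and Lapid \cite{BL} showed that the first step, meromorphic continuation, follows from soft principles. The resulting simplifications are surveyed in \cite{Lap}.

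The problem makes sense for any linear algebraic group, and non-reductive groups arise as soon as one expands an automorphic form along a parabolic subgroup. The unipotent case was solved by Moore \cite{Mo} (see also \cite{Fo}): the automorphic representations correspond to the rational coadjoint orbits, and each occurs once. Howe \cite{Ho} reduced the case of compact solvmanifolds to groups whose nilradical is a Heisenberg group. Corwin \cite{Co} found that multiplicity one can fail for solvable adelic groups. There are also results for particular groups, among them the mirabolic group \cite{Sh}, the Jacobi group \cite{BS}, the $ax+b$ group \cite{De} and $\SL_2(\R)\ltimes\R^2$ \cite{ALMR}.

Our aim is to treat all linear algebraic groups $G$ over a number field $F$. We prove that
\begin{equation}\label{eq: intro}
L^2(G(F)\bs G(\A))\simeq\bigoplus_{\dd}I_\dd\bigl(L^2(R_\dd(F)\bs\tilde R_\dd)\bigr).
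\end{equation}
Here $\dd$ ranges over the rational coadjoint orbits of unipotent type, $R_\dd$ is a reductive group, and $\tilde R_\dd$ is a metaplectic extension of $R_\dd(\A)$. The functor $I_\dd$ tensors with a Weil representation and induces to $G(\A)$. If $G$ is reductive there is a single term. If $G$ is unipotent, all the $R_\dd$ are trivial and \eqref{eq: intro} is Moore's theorem.

Two further statements turn \eqref{eq: intro} into a spectral decomposition. First, $I_\dd$ is fully faithful, so it carries the decomposition for $\tilde R_\dd$ over to $G(\A)$ with no new reducibility and no new equivalences. Second, two summands are disjoint unless their orbits are conjugate at every place, and this equivalence relation has finite classes. Together they give a multiplicity formula, which we evaluate for connected solvable groups. In particular, Moore's multiplicity one theorem extends to all split solvable groups over $\Q$. Over other number fields it fails exactly because of the Grunwald--Wang phenomenon.

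The method is Mackey's analysis of normal subgroups \cite{Ma}. The recursion that defines $\dd$, the notion of unipotent type and the local analogue of $I_\dd$ are due to Duflo \cite{Du}, who described the unitary dual over a local field in these terms. The linear algebra in \S\ref{sec: data}, the reduction to Heisenberg groups in \S\ref{sec: Weil} and Lemma \ref{lem: disjoint} are in substance part of that theory. We include the proofs because we need to keep track of rational structures. Our contribution consists of the global statements, for which we know of no reference in this generality. For non-arithmetic lattices we use Ratner's theorem in place of rationality.

We state the results in \S\ref{sec: prelim}. The inductive step is isolated in \S\ref{sec: principle} and illustrated in \S\ref{sec: example}. Coadjoint orbits are discussed in \S\ref{sec: data}, and the base of the induction in \S\ref{sec: Weil}. The main theorem is proved in \S\ref{sec: conclusion}. The last two sections concern solvable groups and lattices in real groups.

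We should say plainly what is not achieved. We take the reductive theory as given and add nothing to it. In particular, we do not resolve the deeper problem connected with the question of order raised in \cite{BL}. That problem is to show that the Eisenstein series and intertwining operators of all reductive groups over number fields have order one (cf.\ \cite{FL}). Nor do we consider function fields.

\section{Preliminaries and statement of main result}\label{sec: prelim}

\subsection{General notation}
Let $F$ be a number field with ring of adeles $\A$, and fix a non-trivial character $\psi$ of $F\bs\A$. Algebraic groups are linear and may be disconnected. Their Lie algebras are denoted by gothic letters. We write $[G]=G(F)\bs G(\A)$.

Representations are unitary and act on separable Hilbert spaces. Induction is unitary induction, and $\Hom$ denotes bounded intertwining operators. Thus $L^2[G]=\Ind_{G(F)}^{G(\A)}1$. By the product formula, modular characters are trivial on rational points. For a representation $\rho$ of a normal subgroup we put $\rho^g(u)=\rho(gug^{-1})$.

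We write $\ker^1(F,G)$ for the set of everywhere locally trivial classes in $H^1(F,G)$. It is finite \cite{BoSe}.

\subsection{Unipotent groups}\label{sec: unip}
Let $V$ be a unipotent group over a field $k$ of characteristic $0$. By an \emph{orbit of $V$} we mean a coadjoint orbit $\Omega\subset\fr v^*$ defined over $k$. It is closed, and $\Omega(k)$ is a single $V(k)$-orbit, Zariski dense in $\Omega$. If $V$ is normal in $G$, we denote the stabilizer of $\Omega$ by $G_\Omega$.

We use the following results of Kirillov \cite{Ki} and Moore \cite{Mo}. Suppose first that $k$ is local, with a fixed additive character $\psi$. Then $V(k)$ is of type I, and its irreducible representations are
\[
\rho_\Omega=\Ind_{L(k)}^{V(k)}\psi\circ\xi\circ\log,
\]
where $\xi\in\Omega(k)$ and $\fr l$ is any polarization of $\xi$. They are pairwise inequivalent, and the parametrization is compatible with automorphisms.

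Suppose now that $k=F$. The same formula with adelic points defines an irreducible representation $\rho_\Omega$ of $V(\A)$. It is the restricted tensor product of the local representations with respect to their lines of $V(\mathcal O_v)$-fixed vectors. Moreover,
\begin{equation}\label{eq: Moore}
L^2[V]=\bigoplus_\Omega L^2[V]_\Omega,\qquad L^2[V]_\Omega\simeq\rho_\Omega.
\end{equation}
In particular, let $V$ be normal in $G$, let $\Omega,\Omega'$ be orbits over $F$, and let $g\in G(\A)$. Then $\rho_\Omega^g\simeq\rho_{\Omega'}$ if and only if $g_v\Omega'=\Omega$ for all $v$.

\subsection{Unipotent data}
Let $G$ be defined over $k$ and let $f\in\fr g^*(k)$. Put $G_0=G$ and define recursively
\[
V_i=\text{the unipotent radical of }G_i,\qquad
\Omega_i=V_i\cdot(f|_{\fr v_i}),\qquad G_{i+1}=(G_i)_{\Omega_i}.
\]
The groups $G_i$ decrease and the groups $V_i$ increase, so the process becomes stationary. We call $\dd=\dd(f)=(\Omega_i)_{i\ge0}$ a \emph{unipotent datum}, and denote the set of these by $\DD(k)$.

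Let $B$, $V$, $\Omega$ be the final values of $G_i$, $V_i$, $\Omega_i$. Then $B$ is the stabilizer of $\dd$ in $G$, and
\[
R_\dd=R=B/V
\]
is reductive, possibly disconnected. We say that $f$ is of \emph{unipotent type} if it vanishes on the Lie algebra of a Levi subgroup of the stabilizer of $f|_{\fr v}$ in $B$.

\subsection{The functor $I_\dd$}\label{sec: functor}
Let $\dd\in\DD(F)$. Let $\tilde B$ be the group of pairs $(b,T)$, where $b\in B(\A)$ and $T$ is a unitary operator on $L^2[V]_\Omega$ such that
\[
T\rho_\Omega(x)T^{-1}=\rho_\Omega(bxb^{-1}),\qquad x\in V(\A).
\]
It has the tautological representation $\omega(b,T)=T$. Let $\tilde R$ be its quotient by the subgroup $\{(x,\rho_\Omega(x)):x\in V(\A)\}$. This is a central extension of $R(\A)$ by the circle group. The operators
\begin{equation}\label{eq: split}
(T_b\phi)(x)=\phi(b^{-1}xb),\qquad b\in B(F),
\end{equation}
split it over $R(F)$.

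A representation $\sigma$ of $\tilde R$ is \emph{genuine} if each scalar $z$ acts by $z^{-1}$. In that case $\omega\otimes\sigma$ descends to $B(\A)$, and we set
\[
I_\dd(\sigma)=\Ind_{B(\A)}^{G(\A)}(\omega\otimes\sigma).
\]
We write $L^2[\tilde R]$ for the space of genuine square-integrable functions on $R(F)\bs\tilde R$. The definitions of $\tilde R$ and $I_\dd$ apply equally to a datum over a local field.

\subsection{Eisenstein series}
Let $\tilde R^\circ$ be the preimage of $R^\circ(\A)$ in $\tilde R$. A smooth $\phi\in L^2[V]_\Omega$ defines a continuous function $\theta_\phi(\tilde b)=(\omega(\tilde b)\phi)(1)$ on $B(F)\bs\tilde B$. If $e$ is a continuous genuine function on $R^\circ(F)\bs\tilde R^\circ$, then $\theta_\phi e$ is a function on $[B^\circ]$. For $h\in C_c(G(\A))$ put
\begin{equation}\label{eq: Theta}
\Theta_{h,\phi}(e)(g)=\sum_{\gamma\in B^\circ(F)\bs G(F)}\int_{B^\circ(\A)}(\theta_\phi e)(b)\,h(b^{-1}\gamma g)\,\nu(b)\,db.
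\end{equation}
Here $db$ is a left Haar measure and $\nu$ is the character that normalizes induction from $B^\circ(\A)$ to $G(\A)$.

Let $P$ be a parabolic subgroup of $R^\circ$. Let $E(\varphi,\lambda)$, $\lambda\in\fr a_{P,\mathbb C}^*$, be a genuine Eisenstein series on $\tilde R^\circ$ in the sense of \cite{MW}; this makes sense by part (2) of the theorem below. We allow $P=R^\circ$. The \emph{Eisenstein series of $G$} are the functions
\[
\mathcal E(h,\phi,\varphi,\lambda)=\Theta_{h,\phi}(E(\varphi,\lambda)).
\]

\subsection{The main result}

\begin{theorem}\label{thm: main}
Let $G$ be a linear algebraic group over $F$.
\begin{enumerate}
\item The map $f\mapsto\dd(f)$ identifies the $G(F)$-orbits of unipotent type in $\fr g^*(F)$ with $G(F)\bs\DD(F)$.
\item The extension $\tilde R_\dd$, together with its rational splitting, comes from the metaplectic double cover of a symplectic group via an $F$-morphism $R_\dd\to\Sp(W)$.
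\item There is a unitary $G(\A)$-isomorphism
\[
\bigoplus_{\dd\in G(F)\bs\DD(F)}I_\dd(L^2[\tilde R_\dd])\longrightarrow L^2[G].
\]
\item The functor $I_\dd$ commutes with direct integrals, and
\[
\Hom_{G(\A)}(I_\dd(\sigma),I_\dd(\sigma'))=\Hom_{\tilde R_\dd}(\sigma,\sigma').
\]
\item If $\dd$ and $\dd'$ are not $G(F_v)$-conjugate, then $I_\dd(\sigma)$ and $I_{\dd'}(\sigma')$ are disjoint already as representations of $G(F_v)$. The data that are conjugate to $\dd$ at every place are $G(\A)$-conjugate to $\dd$. Their $G(F)$-classes are parametrized by the finite set
\[
S(\dd)=\Ker\bigl(\ker^1(F,B)\to\ker^1(F,G)\bigr).
\]
\item The irreducible subrepresentations of $L^2[G]$ are, up to equivalence, the $I_\dd(\sigma)$ with $\sigma$ an irreducible subrepresentation of $L^2[\tilde R_\dd]$. The multiplicity of $I_\dd(\sigma)$ is finite and equals
\[
\sum_{\dd'\in S(\dd)}\dim\Hom(\sigma_{\dd'},L^2[\tilde R_{\dd'}]),
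\]
where $\sigma_{\dd'}$ is the transport of $\sigma$ by an element of $G(\A)$ that carries $\dd$ to $\dd'$.
\item The series $\mathcal E(h,\phi,\varphi,\lambda)$ is meromorphic in $\lambda$. It is regular wherever $E(\varphi,\lambda)$ is, and it satisfies the same functional equations. As $\varphi$ ranges over the discrete spectra of the Levi subgroups of $\tilde R^\circ$, the wave packets of these series over $\operatorname{Re}\lambda=0$ span a dense subspace of the summand indexed by $\dd$.
\end{enumerate}
\end{theorem}

For solvable groups everything can be computed.

\begin{theorem}\label{thm: solv}
Let $G=T\ltimes U$ be connected and solvable, with maximal torus $T$. For an orbit $\Omega$ of $U$ over $F$ let $T_\Omega$ be its stabilizer in $T$. The extension $\tilde T_\Omega$ is commutative. Let $X_\Omega$ be the set of its genuine characters that are trivial on $T_\Omega(F)$, with its translation invariant measure. Then
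\[
L^2[G]\simeq\bigoplus_\Omega m(\Omega)\int^\oplus_{X_\Omega}I_\Omega(\chi)\,d\chi,\qquad
m(\Omega)=\#\Ker\bigl(\ker^1(F,T_\Omega)\to\ker^1(F,T)\bigr).
\]
Here $\Omega$ runs over the orbits over $F$ up to $T(\A)$-conjugacy. The representations $I_\Omega(\chi)$ are irreducible and pairwise inequivalent.
\end{theorem}

The counterpart for lattices in real groups is Theorem \ref{thm: real}.

\section{A principle of reduction}\label{sec: principle}

In this section $U$ is a normal unipotent subgroup of $G$ and $\Omega$ is an orbit of $U$. The first two lemmas hold over a local field and over $\A$. In them we use the same letter for a group and for its group of points. A representation is \emph{$\Omega$-isotypic} if its restriction to $U$ is a multiple of $\rho_\Omega$.

\subsection{Restriction and induction}

\begin{lemma}\label{lem: restr}
Let $V\supset U$ be a normal unipotent subgroup of $G$ and suppose that $G_\Omega=G$. Let $\Omega'$ be an orbit of $V$. Let $\pi$ be induced from an $\Omega'$-isotypic representation of a closed subgroup containing $V$. If $\Omega'|_{\fr u}=\Omega$, then $\pi$ is $\Omega$-isotypic. Otherwise $\pi|_U$ contains no copy of $\rho_\Omega$.
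\end{lemma}

\begin{proof}
Take a rational point $\xi\in\Omega'$ and a flag of ideals of $\fr v$ passing through $\fr u$. Vergne's polarization $\fr l$ of $\xi$ attached to this flag meets $\fr u$ in a polarization of $\xi|_{\fr u}$. Hence $\rho_{\Omega'}$ is induced from a representation of $LU$ whose restriction to $U$ is $\rho_{U\xi|_{\fr u}}$. It follows that $\pi|_U$ is a direct integral of $G$-conjugates of the latter representation. Since $\Omega$ is $G$-stable, these conjugates are all equivalent to $\rho_\Omega$ if $\xi|_{\fr u}\in\Omega$, and none of them is otherwise.
\end{proof}

\begin{lemma}\label{lem: ff}
Induction from $G_\Omega$ to $G$ is fully faithful on $\Omega$-isotypic representations. In the local case, the spectral measure of $U$ on the induced representation is carried by the $G$-orbit of $\rho_\Omega$.
\end{lemma}

\begin{proof}
We treat the adelic case; the local one is the same with a single place. Since $U(\A)$ need not be of type I, we argue place by place.

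Let $Y=G_\Omega(\A)\bs G(\A)$. The restriction of $\Ind\tau$ to $U(\A)$ is $\int_Y^\oplus\tau^y$. On $U(F_v)$, the fiber $\tau^y$ is a multiple of the irreducible representation $p_v(y)$ attached to $y_v^{-1}\Omega$. The map $p_v$ from $Y$ to the unitary dual of $U(F_v)$ is Borel. As $U(F_v)$ is of type I, the spectral projection of a Borel subset $E$ of the dual is multiplication by the characteristic function of $p_v^{-1}(E)$. Any intertwining operator between two such induced representations commutes with these projections.

The countably many maps $p_v$ separate the points of the standard Borel space $Y$, so they generate its Borel structure. An intertwining operator therefore commutes with $L^\infty(Y)$. By the imprimitivity theorem \cite{Ma}, it is induced from a unique intertwining operator for $G_\Omega(\A)$.
\end{proof}

\subsection{Unfolding}
Now let the ground field be $F$. We write $L^2[G_\Omega]_\Omega$ for the $\Omega$-isotypic part of $L^2[G_\Omega]$.

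\begin{proposition}[Principle of reduction]\label{prop: unfold}
We have
\[
L^2[G]\simeq\bigoplus_\Omega\Ind_{G_\Omega(\A)}^{G(\A)}L^2[G_\Omega]_\Omega,
\]
where $\Omega$ ranges over the orbits of $U$ modulo $G(F)$. On each summand the isomorphism is
\[
\Phi\longmapsto\sum_{\gamma\in G_\Omega(F)\bs G(F)}\Phi(\gamma\,\cdot)(1).
\]
If $C\subset G(\A)$ is compact, then $G(F)\cap G_\Omega(\A)C$ is a finite union of cosets $G_\Omega(F)\gamma$.
\end{proposition}

\begin{proof}
The subgroup $G(F)U(\A)$ is closed, and $\Ind_{G(F)}^{G(F)U(\A)}1=L^2[U]$, with $G(F)$ acting by conjugation. This action permutes the summands of \eqref{eq: Moore} as it permutes the orbits. Thus
\[
L^2[U]=\bigoplus_\Omega\Ind_{G_\Omega(F)U(\A)}^{G(F)U(\A)}L^2[U]_\Omega.
\]
We induce to $G(\A)$, passing through $G_\Omega(\A)$.

The representation of $G_\Omega(\A)$ induced from $L^2[U]_\Omega$ is an $\Omega$-isotypic summand of $L^2[G_\Omega]$. On $U(\A)$, its orthogonal complement is a direct integral of $G_\Omega(\A)$-conjugates of the $\rho_{\Omega'}$ with $\Omega'\ne\Omega$. None of these is equivalent to $\rho_\Omega$. Hence the summand is $L^2[G_\Omega]_\Omega$. The formula for the isomorphism is that of induction in stages.

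For the last assertion, fix a unit vector $w$ of $\rho_\Omega$. Take $h\in C_c(U(\A))$ non-negative and of integral $1$, with support so small that $\|\rho_\Omega^c(h)w\|\ge\frac12$ for all $c\in C$. If $\gamma\in G(F)\cap G_\Omega(\A)C$, then $h$ acts on $L^2[U]_{\gamma^{-1}\Omega}$ with norm at least $\frac12$. But $[U]$ is compact, so $h$ acts compactly on $L^2[U]$. Only finitely many orbits $\gamma^{-1}\Omega$ can therefore occur.
\end{proof}

\section{An example: \texorpdfstring{$\SL_2\ltimes\G_a^2$}{the special affine group}}\label{sec: example}

Let $G=\SL_2\ltimes U$ with $U=\G_a^2$. Modulo $G(F)$ there are two orbits of $U$. The zero orbit is $G$-stable and contributes $L^2[\SL_2]$.

A non-zero $\xi\in\fr u^*(F)$ has stabilizer $G_1=N\ltimes U$, where $N\simeq\G_a$. This group is unipotent, so the recursion takes one more step. The orbits of $G_1$ that lie over $\xi$ are the characters $\psi_a$, $a\in F$, given by $\psi\circ\xi$ on $U(\A)$ and by $x\mapsto\psi(ax)$ on $N(\A)$. For each of them $R=1$. We obtain
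\[
L^2[G]=L^2[\SL_2]\oplus\bigoplus_{a\in F}\pi_a,\qquad \pi_a=\Ind_{G_1(\A)}^{G(\A)}\psi_a.
\]
By Lemma \ref{lem: ff}, the $\pi_a$ are irreducible and pairwise inequivalent.

Compare this with the lattice $\SL_2(\Z)\ltimes\Z^2$ in $G(\R)$ (cf.\ \cite{ALMR}). The classes of non-trivial characters of $\Z^2\bs\R^2$ are indexed by an integer $m\ge1$, and their extensions to $G_1(\R)$ by a further integer $n$. The resulting representation of $G(\R)$ depends only on $nm^2$. The one with $n=0$ occurs infinitely often. Thus the finiteness in Theorem \ref{thm: main}(6) is special to the adelic setting.

\begin{remark}
For the mirabolic subgroup of $\GL_n$ there are $n$ classes of data, with $R=\GL_k$ for $0\le k<n$. In this case \eqref{eq: intro} is the $L^2$ form of the Fourier expansion of Piatetski-Shapiro and Shalika.
\end{remark}

\section{Unipotent data and coadjoint orbits}\label{sec: data}

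\subsection{}\label{sec: recursion}
Let $U$ be the unipotent radical of $G$. The definition gives the following recursive description. A datum of $G$ consists of an orbit $\Omega_0$ of $U$, together with a datum of $G_1=G_{\Omega_0}$ whose first orbit restricts to $\Omega_0$. Two data with the same $\Omega_0$ are conjugate under $G(k)$ if and only if they are conjugate under $G_1(k)$.

If $G_1=G$, the only datum beginning with $\Omega_0$ is the constant one. We call this the \emph{stable case}. Otherwise $G_1$ is a proper algebraic subgroup, and we may apply Noetherian induction.

In the stable case let $\xi\in\Omega_0(k)$, and denote its stabilizers by $G(\xi)$ and $U(\xi)$. Then $G=G(\xi)U$, so a Levi subgroup of $G(\xi)$ is also a Levi subgroup of $G$. Consequently,
\begin{equation}\label{eq: Levi}
G=R\ltimes U\quad\text{with $R$ fixing $\xi$.}
\end{equation}
Any two such $R$ are conjugate under $U(\xi)(k)$.

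\subsection{Proof of Theorem \ref{thm: main}(1)}
We use a standard observation of Pukanszky.

\begin{lemma}\label{lem: Puk}
Let $f\in\fr g^*(k)$, $\xi=f|_{\fr u}$ and $G_1=G_{U\xi}$. Then $U(\xi)(k)\cdot f=f+\fr g_1^\perp(k)$.
\end{lemma}

\begin{proof}
For $X\in\fr u(\xi)$ the form $Xf$ vanishes on the ideal $\fr u$. Hence $X^2f=0$ and $\exp(X)f=f+Xf$. An element $Y\in\fr g$ is annihilated by all these forms $Xf$ if and only if $Y\xi$ vanishes on $\fr u(\xi)$. This means that $Y\xi\in\fr u\xi$, that is, $Y\in\fr g_1$.
\end{proof}

By the lemma, restriction to $\fr g_1$ is a bijection from the $G_1(k)$-orbits in $\fr g^*(k)$ lying over $\Omega_0$ to those in $\fr g_1^*(k)$. It respects the recursion of \S\ref{sec: recursion} and the property of being of unipotent type. By induction we are reduced to the stable case.

In that case every orbit over $\Omega_0$ contains a form that restricts to $\xi$. Such a form is of unipotent type exactly when it is the extension of $\xi$ by zero on $\fr r$, for some $R$ as in \eqref{eq: Levi}. These extensions exist and are all conjugate. \qed

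\section{The stable case}\label{sec: Weil}

Let $B=R\ltimes V$, where $R$ is reductive and fixes $\xi\in\fr v^*(F)$, and let $\Omega=V\xi$.

\subsection{Reduction to a Heisenberg group}
The following proposition proves part (2) of Theorem \ref{thm: main}.

\begin{proposition}\label{prop: Weil}
One can attach to $(\fr v,\xi)$ a symplectic space $W$, compatibly with isomorphisms and with field extensions, such that the following holds. The extension $\tilde R$ is the pullback under $R\to\Sp(W)$ of the metaplectic extension of $\Sp(W)(\A)$, and the splitting \eqref{eq: split} is the pullback of Weil's splitting over $\Sp(W)(F)$.
\end{proposition}

\begin{proof}
Let $\bar{\fr v}$ be the quotient of $\fr v$ by the largest ideal contained in $\Ker\xi$. Then $\xi$ is injective on the center $\fr z$ of $\bar{\fr v}$. Let $\fr z_2$ be the second term of the upper central series of $\bar{\fr v}$, and let $\bar{\fr a}$ be the center of $\fr z_2$.

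Suppose first that $\bar{\fr a}=\fr z$. The bracket is then non-degenerate on $\fr z_2/\fr z$. Hence $\bar{\fr v}=\fr z_2+\fr c$, where $\fr c$ is the centralizer of $\fr z_2$. The ideal $\fr c/\fr z$ of the nilpotent algebra $\bar{\fr v}/\fr z$ meets the center trivially, so it vanishes. Thus $\bar{\fr v}$ is zero or is the Heisenberg algebra of $W=\Ker(\xi|_{\bar{\fr v}})$. In this case the assertion is Weil's theorem \cite{We}: the extension is obtained from a double cover, and the operators \eqref{eq: split}, which preserve the theta distribution, lie in that double cover.

Suppose now that $\bar{\fr a}\ne\fr z$, and let $\fr a\subset\fr v$ be its preimage. This is an $R$-stable ideal with $\xi([\fr a,\fr a])=0$ and $\xi([\fr v,\fr a])\ne0$. The stabilizer $V'$ of $\xi|_{\fr a}$ is therefore a proper $R$-stable subgroup of $V$. Put $\Omega'=V'\cdot(\xi|_{\fr v'})$.

The algebra $\fr v'$ is coisotropic for $\xi([\cdot,\cdot])$, so a polarization of $\xi|_{\fr v'}$ is a polarization of $\xi$. Hence $\Ind_{V'(\A)}^{V(\A)}\rho_{\Omega'}\simeq\rho_\Omega$. We apply Proposition \ref{prop: unfold} to $V$ and its normal subgroup $\exp\fr a$. It shows that summation over $V'(F)\bs V(F)$ is an isomorphism
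\begin{equation}\label{eq: sum}
\Ind_{V'(\A)}^{V(\A)}L^2[V']_{\Omega'}\longrightarrow L^2[V]_\Omega.
\end{equation}
If $T'$ implements $r\in R(\A)$ on $L^2[V']_{\Omega'}$, then
\[
(T\Phi)(x)=|\det(r|\fr v/\fr v')|^{-1/2}\,T'\Phi(r^{-1}xr)
\]
implements $r$ on the left-hand side of \eqref{eq: sum}. This identifies the extensions of $R(\A)$ attached to $\Omega'$ and to $\Omega$. The map \eqref{eq: sum} commutes with conjugation by $R(F)$, so the rational splittings correspond as well. We conclude by induction on $\dim V$. No choices were made, which gives the asserted compatibilities.
\end{proof}

Over a local field the same argument, without the rational splittings, shows that $\tilde R$ comes from a double cover.

\subsection{}
\begin{lemma}\label{lem: stable}
The map $\phi\otimes e\mapsto\theta_\phi e$ extends to an isomorphism
\[
\omega\otimes L^2[\tilde R]\longrightarrow L^2[B]_\Omega.
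\]
Moreover, $\Hom(\omega\otimes\sigma,\omega\otimes\sigma')=\Hom(\sigma,\sigma')$ for all genuine $\sigma,\sigma'$.
\end{lemma}

\begin{proof}
We saw in the proof of Proposition \ref{prop: unfold} that $L^2[B]_\Omega$ is induced from the representation $L^2[V]_\Omega$ of $B(F)V(\A)$. By \eqref{eq: split}, this representation is the restriction of $\omega$. The first claim is therefore the projection formula for induction. The second follows from Schur's lemma, since $V(\A)$ acts irreducibly on $\omega$ and trivially on $\sigma$ and $\sigma'$.
\end{proof}

\section{Conclusion of proof}\label{sec: conclusion}

We now prove parts (3)--(7) of Theorem \ref{thm: main}. Let $U$ be the unipotent radical of $G$.

\subsection{The decomposition}\label{sec: induction}
By Proposition \ref{prop: unfold}, it suffices to decompose $L^2[G_1]_{\Omega_0}$ for each orbit $\Omega_0$ of $U$, where $G_1=G_{\Omega_0}$. If $G_1=G$, this is Lemma \ref{lem: stable}.

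Otherwise part (3) holds for $G_1$ by induction. By Lemma \ref{lem: restr}, the $\Omega_0$-isotypic part of $L^2[G_1]$ is the sum of those terms whose datum has first orbit restricting to $\Omega_0$. By \S\ref{sec: recursion}, the $G_1(F)$-classes of such data correspond to the $G(F)$-classes of data of $G$ that begin with a conjugate of $\Omega_0$. Induction in stages gives part (3).

For part (4), write $I_\dd$ as the functor $\sigma\mapsto\omega\otimes\sigma$ followed by the successive inductions from $G_{i+1}(\A)$ to $G_i(\A)$. By Lemma \ref{lem: restr}, the representation to be induced from $G_{i+1}(\A)$ is $\Omega_i$-isotypic. Each step is thus fully faithful, by Lemmas \ref{lem: stable} and \ref{lem: ff}. Each step also commutes with direct integrals. The same proof works over a local field.

\subsection{Coincidences}
\begin{lemma}\label{lem: disjoint}
Let $k$ be local and let $\dd,\dd'\in\DD(k)$. If $\Hom_{G(k)}(I_\dd(\sigma),I_{\dd'}(\sigma'))\ne0$, then $\dd$ and $\dd'$ are $G(k)$-conjugate.
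\end{lemma}

\begin{proof}
The spectral measures of $U(k)$ on the two representations are not mutually singular. By Lemma \ref{lem: ff}, $\Omega_0$ and $\Omega'_0$ are conjugate, and we may assume that they are equal. If $G_1=G$ we are done. Otherwise the same lemma provides a non-zero intertwining operator for $G_1(k)$, and we use induction.
\end{proof}

The restriction of the adelic representation $I_\dd(\sigma)$ to $G(F_v)$ is induced from an $\Omega$-isotypic representation of $B(F_v)$. It is therefore in the image of the local functor $I_\dd$, and the lemma gives the first assertion of part (5).

Suppose that $\dd'$ is conjugate to $\dd$ at every place. The transporter $Z\subset G$ from $\dd$ to $\dd'$ is a $B$-torsor over $F$ with points in every $F_v$. For almost all $v$, an $F_v$-point of the finite scheme $Z/B^\circ$ is integral, and it lifts to $Z(\mathcal O_v)$ by Lang's theorem and Hensel's lemma. Hence $Z(\A)\ne\emptyset$.

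The data over $F$ that are geometrically conjugate to $\dd$ correspond to the $F$-points of $G/B$. Indeed, a Galois-stable datum is of the form $\dd(f)$, where $f$ is any rational extension of a rational point of its last orbit. The $G(F)$-orbits on $(G/B)(F)$ are parametrized by the kernel of $H^1(F,B)\to H^1(F,G)$, the class of $\dd'$ being that of $Z$. This proves part (5).

\subsection{Multiplicities}
By part (4), every subrepresentation of $I_\dd(L^2[\tilde R])$ is the image under $I_\dd$ of a subrepresentation of $L^2[\tilde R]$. The description and the formula in part (6) now follow from parts (3)--(5).

It remains to see that an irreducible $\sigma$ has finite multiplicity in $L^2[\tilde R]$. We pass to the double cover. Choose a non-zero vector of $\sigma$ that is finite under a maximal compact subgroup at infinity and under an open compact subgroup at the finite places. It is annihilated by an ideal of finite codimension in the center of the enveloping algebra. Its images in $L^2[\tilde R]$ are automorphic forms of a fixed level and type. Since $R^\circ(\A)\bs R(\A)$ is compact, they are determined by their restrictions to finitely many cosets of $\tilde R^\circ$. By Harish-Chandra's finiteness theorem \cite{HC}, they span a finite-dimensional space.

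\subsection{Eisenstein series}
Apply the last assertion of Proposition \ref{prop: unfold} successively to the pairs $G_{i+1}\subset G_i$. It shows that for $g$ in a compact set only finitely many $\gamma$ contribute to \eqref{eq: Theta}. Each integral there is over a compact set. Thus $\Theta_{h,\phi}$ is a linear map that is continuous for locally uniform convergence. The statements on meromorphy and functional equations follow from those for $\tilde R^\circ$ \cite[Ch.~IV and VI]{MW}.

Summation over the finite group $R^\circ(F)\bs R(F)$ is a bounded surjection
\[
\Ind_{\tilde R^\circ}^{\tilde R}L^2[\tilde R^\circ]\longrightarrow L^2[\tilde R].
\]
Applying $I_\dd$, we obtain a surjection from $\Ind_{B^\circ(\A)}^{G(\A)}(\omega\otimes L^2[\tilde R^\circ])$ onto the summand indexed by $\dd$. The vectors
\[
g\longmapsto\int_{B^\circ(\A)}h(b^{-1}g)\,\nu(b)\,b\cdot(\phi\otimes e)\,db
\]
span a dense subspace of the source. By the formulas in Proposition \ref{prop: unfold} and Lemma \ref{lem: stable}, their images are the functions $\Theta_{h,\phi}(e)$. By Langlands's theorem \cite[Ch.~VI]{MW}, we may restrict $e$ to wave packets of Eisenstein series with compactly supported amplitudes. Finally, $\Theta_{h,\phi}$ commutes with the integration over $\lambda$, by continuity.

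Theorem \ref{thm: main} is proved.

\section{The solvable case}\label{sec: solv}

\subsection{}
We need a well-known property of the metaplectic group.

\begin{lemma}\label{lem: commute}
Let $k$ be local and let $r\in\Sp(W)(k)$ be semisimple. If $g\in\Sp(W)(k)$ commutes with $r$, then their lifts to the metaplectic group commute.
\end{lemma}

\begin{proof}
The commutator with a lift of $r$ is a continuous character $c$ of the centralizer of $r$. This centralizer is connected as an algebraic group and contains a maximal torus. Hence the elements $g$ that are regular semisimple in $\Sp(W)$ are dense in it. At a lift $\tilde g$ of such an element the character of the Weil representation does not vanish \cite{Th}. Since $\tilde g$ is conjugate to $c(g)\tilde g$, we get $c(g)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: solv}}
Here $G_\Omega=T_\Omega\ltimes U$ has unipotent radical $U$. A datum is therefore just an orbit $\Omega$ of $U$, and $R=T_\Omega$. By Proposition \ref{prop: Weil} and Lemma \ref{lem: commute}, the group $\tilde R$ is commutative. Thus $L^2[\tilde R]=\int^\oplus_{X_\Omega}\chi\,d\chi$. Since $G/G_\Omega=T/T_\Omega$, the set $S(\Omega)$ has $m(\Omega)$ elements.

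Let $\Omega'$ be an orbit over $F$ that is $T(\A)$-conjugate to $\Omega$. Then $T_{\Omega'}=R$. In view of Theorem \ref{thm: main}, it remains to show that $\Omega'$ contributes the same representations as $\Omega$. In other words, transport from $\Omega$ to $\Omega'$ must match the two splittings over $R(F)$.

By \eqref{eq: Levi} and the conjugacy of Levi subgroups, $R$ fixes points $\xi\in\Omega(F)$ and $\xi'\in\Omega'(F)$. Let $U^R$ be the centralizer of $R$ in $U$. The $R$-fixed points of $\Omega'(F_v)$ form a single $U^R(F_v)$-orbit. Indeed, if $u\xi'$ is $R$-fixed, then $u^{-1}Ru$ and $R$ are Levi subgroups of the stabilizer of $\xi'$. After multiplying $u$ on the right by an element of $U(\xi')(F_v)$ we may assume that $u$ normalizes $R$, and then it centralizes $R$.

Arguing with the transporter as in \S\ref{sec: conclusion}, we find $g\in(TU^R)(\A)$ with $g\xi=\xi'$. By Proposition \ref{prop: Weil}, $g$ induces an $R$-equivariant symplectic isomorphism $W(\A)\to W'(\A)$. The identifications in that proof commute with transport of structure. Hence transport by $g$ is the pullback of the induced isomorphism of metaplectic groups.

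Fix $r\in R(F)$. The pairs $(W,r)$ and $(W',r)$ are isomorphic at every place. The centralizer of $r$ in $\Sp(W)$ is a product of restrictions of scalars of general linear, unitary and symplectic groups, so it satisfies the Hasse principle. Hence there is an isomorphism $j:(W,r)\to(W',r)$ over $F$. Being rational, $j$ matches Weil's lifts of $r$. The element $j^{-1}g$ commutes with $r$, so by Lemma \ref{lem: commute} it fixes the lift of $r$. Therefore $g$ also matches the two lifts. \qed

\begin{corollary}
The representation $L^2[G]$ is multiplicity free for all $F$-split connected solvable groups $G$ if and only if, for every $n$, each element of $F$ that is an $n$-th power at all places is an $n$-th power. This holds for $F=\Q$ and fails for $F=\Q(\sqrt7)$.
\end{corollary}

\begin{proof}
If $T$ is split, then $T_\Omega\simeq\G_m^r\times\prod_i\mu_{n_i}$, and $m(\Omega)=\prod_i\#\ker^1(F,\mu_{n_i})$. Conversely, $T_\Omega=\mu_n$ occurs when $\G_m$ acts on $\G_a$ by $n$-th powers. Over $\Q$, an $n$-th power is detected by its valuations and its sign. In $\Q(\sqrt7)$, the number $16$ is an eighth power at every place but is not an eighth power.
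\end{proof}

\section{The case of lattices in real groups}\label{sec: real}

In this section $G$ is the group of real points of a linear algebraic group, and the superscript $\circ$ denotes the identity component in the real topology.

\begin{theorem}\label{thm: real}
For every lattice $\Gamma$ in $G$ there is a countable decomposition
\[
L^2(\Gamma\bs G)\simeq\bigoplus_j I_{\dd_j}\bigl(\Ind_{\tilde\Lambda_j}^{\tilde R_j}\sigma_j\bigr),\qquad \dd_j\in\DD(\R),
\]
with the following properties.
\begin{enumerate}
\item $\Lambda_j$ is a closed subgroup of the reductive group $R_j=R_{\dd_j}(\R)$, and $\sigma_j$ is a finite-dimensional genuine representation of its preimage $\tilde\Lambda_j$.
\item $\Lambda_j^\circ$ is normal in $R_j^\circ$ and compact modulo its center.
\item $(\Lambda_j\cap R_j^\circ)/\Lambda_j^\circ$ is a lattice in $R_j^1/\Lambda_j^\circ$, where $R_j^1$ is a closed connected normal subgroup of $R_j^\circ$ and $R_j^\circ/R_j^1$ is a vector group.
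\end{enumerate}
The functors $I_{\dd_j}$ are fully faithful, and summands with non-conjugate data are disjoint.
\end{theorem}

The problem is thereby reduced to the classical one of a lattice in a reductive group with a finite-dimensional unitary multiplier. The last sentence of the theorem was proved in \S\ref{sec: conclusion}.

\subsection{A class of discrete subgroups}
The stabilizers that occur in the induction need not meet $\Gamma$ in lattices, so we enlarge the class of subgroups. Let $G^+$ be the closed normal subgroup generated by the unipotent one-parameter subgroups of $G$. Call a discrete subgroup $\Gamma$ \emph{ample} if it is a lattice in $\overline{\Gamma G^+}$. Every lattice is ample. We prove the theorem for all ample $\Gamma$.

We have $G^\circ/G^+\simeq K\times\R^r$ with $K$ compact. Let $E\subset\R^r$ be the span of the image of $\Gamma\cap G^\circ$, and let $G^1$ be the preimage of $K\times E$. Then $G^1$ is connected and normalized by $\Gamma$, and $\Gamma\cap G^\circ$ is a lattice in $G^1$.

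We use two results about a lattice $\Delta$ in a connected Lie group $H$.
\begin{itemize}
\item (Mostow; see \cite{Ge}.) Let $N$ be the nilradical of $H$, and let $C$ be its largest connected compact semisimple normal subgroup. Then $\Delta\cap CN$ is a cocompact lattice in $CN$.
\item (Ratner \cite{Ra}.) Let $H'\subset H$ be a connected subgroup generated by Ad-unipotent one-parameter subgroups. Then $\overline{\Delta H'}=\Delta L$ for a closed connected subgroup $L\supset H'$ in which $\Delta\cap L$ is a lattice.
\end{itemize}

\subsection{The inductive step}
Let $U$ be the unipotent radical of $G$. We have $G^1=M\ltimes U$, where $M$ lies in a Levi subgroup and its center acts semisimply on $\fr u$. The nilradical of $G^1$ is therefore $Z\times U$, where $Z\subset M$ is central in $G^1$. With $C$ as above for $H=G^1$, put $D=CZ$.

The group $D$ commutes with $U$ and is normalized by $\Gamma$. Its irreducible representations are finite-dimensional. The group $\Gamma$ permutes them with finite orbits, because $G^1$ fixes their classes.

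By Mostow's theorem, $\Gamma DU$ is closed and
\[
\VV=\Ind_\Gamma^{\Gamma DU}1=L^2((\Gamma\cap DU)\bs DU)
\]
is the $L^2$-space of a compact quotient. It is thus a direct sum of representations $\kappa\otimes\rho_\Omega$ of $D\times U$, each with finite multiplicity. Let $\VV_\Omega$ be its $\Omega$-isotypic part. The proof of Proposition \ref{prop: unfold}, with $\VV$ in place of $L^2[U]$, gives
\begin{equation}\label{eq: realunfold}
L^2(\Gamma\bs G)\simeq\bigoplus_\Omega\Ind_{G_\Omega}^G L^2(\Gamma_\Omega\bs G_\Omega)_\Omega,\qquad \Gamma_\Omega=\Gamma\cap G_\Omega.
\end{equation}
The sum is over the $\Gamma$-classes of orbits with $\VV_\Omega\ne0$.

\begin{lemma}\label{lem: ample}
If $\VV_\Omega\ne0$, then $\Gamma_\Omega$ is ample in $G_\Omega$.
\end{lemma}

\begin{proof}
Choose $\kappa$ such that $\kappa\otimes\rho_\Omega$ occurs in $\VV$. All its $\Gamma$-conjugates occur too, and only finitely many representations of $D$ appear among them. Test functions on $DU$ act compactly on $\VV$. As in Proposition \ref{prop: unfold}, it follows that a compact subset of $G$ meets only finitely many cosets $\gamma G_\Omega$ with $\gamma\in\Gamma$. Hence $\Gamma_\Omega\bs G_\Omega\to\Gamma\bs G$ is a closed embedding.

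Apply Ratner's theorem in $G^1$ to the subgroup $G_\Omega^+$. The resulting connected group $L$ is contained in the locally finite union $\Gamma G_\Omega$, and hence in $G_\Omega$. Therefore
\[
\overline{\Gamma_\Omega G_\Omega^+}=\Gamma_\Omega L.
\]
This group has identity component $L$, and $\Gamma_\Omega\cap L$ is a lattice in $L$. So $\Gamma_\Omega$ is a lattice in it.
\end{proof}

\subsection{Proof of Theorem \ref{thm: real}}
By \eqref{eq: realunfold} and Lemma \ref{lem: ample}, the induction of \S\ref{sec: induction} applies. It reduces us to the stable case $G_\Omega=G$.

Put $R=G/U$, $R^1=G^1/U$ and $\Lambda=\Gamma DU/U$. Then $\Lambda^\circ\simeq D$, and properties (2) and (3) hold. We have
\[
\VV_\Omega=\omega\otimes\mathcal M,\qquad\mathcal M=\Hom_U(\rho_\Omega,\VV),
\]
where $\mathcal M$ is a genuine representation of $\tilde\Lambda$. The $D$-isotypic subspaces of $\mathcal M$ are finite-dimensional, and $\Gamma$ permutes them with finite orbits. Hence $\mathcal M$ is a direct sum of finite-dimensional representations $\sigma_j$. The projection formula gives
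\[
L^2(\Gamma\bs G)_\Omega=\Ind_{\Gamma DU}^G\VV_\Omega\simeq\bigoplus_j\omega\otimes\Ind_{\tilde\Lambda}^{\tilde R}\sigma_j,
\]
as required. \qed

\end{document}
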